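# Effective degeneration of Kähler–Einstein metrics of negative scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song and Song–Sturm–Wang identified the pointed Gromov–Hausdorff limits of compact Kähler–Einstein manifolds of negative scalar curvature. We make their theorems quantitative and control the collapsing regions, which pointed limits do not see. Uniformly over the moduli space, the distance to the thick part, the Kähler potential and the logarithm of the volume of a unit ball are all comparable to the double logarithm of the inverse distance to the non-klt locus. In particular, the diameter of a non-klt degeneration has exact order $\log\log(1/|t|)$. We also prove convergence with a rate, extend it to non-smoothable stable varieties, and compute the asymptotics of the small eigenvalues.

## 1. Introduction

A *stable variety* is a connected projective semi-log canonical (slc) variety $X$ with $K_X$ ample. Its regular part carries a canonical metric $\omega$ with $\mathrm{Ric}(\omega)=-\omega$ [BG, S]. A *stable family* is a flat projective morphism $\pi:\mathcal X\to S$ to an irreducible quasi-projective variety, with stable $n$-dimensional fibres $X_t$, such that some $\omega_{\mathcal X/S}^{[m]}$ is a line bundle.

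Let $Z\subset\mathcal X$ be the closed set of points at which the fibre is not klt. Using any projective embedding of $\mathcal X$, put
$$\ell(x)=\log\Big(3+\log^+\frac1{\operatorname{dist}(x,Z)}\Big),$$
with $\ell=\log3$ if $Z=\emptyset$. A smooth Hermitian metric on $\omega^{[m]}_{\mathcal X/S}$ gives a fibrewise volume form $\Omega$. The potential of the Kähler–Einstein metric $\omega_t$ of $X_t$ is $\varphi_t=\log(\omega_t^n/\Omega)$.

### Previous results

Song [S] proved that, in a one-parameter family with smooth general fibre, $(X_t,\omega_t)$ converges in the pointed Gromov–Hausdorff sense, without loss of volume, to a union of complete spaces homeomorphic to $X_0\setminus Z$. He also showed that, on each component of the limit, boundedness of the potential is equivalent to boundedness of the distance. Song–Sturm–Wang [SSW] extended this to all sequences of such Kähler–Einstein manifolds with bounded volume.

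For a single stable variety, Fu–Song [FS], building on [GSS], proved that the metric completion is a union of RCD spaces homeomorphic to the klt locus. These results give no rate of convergence and no growth rate for the distance.

Di Nezza–Guedj–Guenancia [DGG] proved $\varphi\ge-C\ell$, with a nearly optimal coefficient, on a stable variety and in one-parameter families with irreducible central fibre. Tang [Ta] refined the bound on a stable variety. He proved an upper bound of the same order when there is a suitable resolution with all discrepancies equal to $-1$, and left the general case open.

The collapsing region is understood for normal crossing and toroidal degenerations [Ti, Ru, Zh] and in special examples [FHJ], where model metrics exist. Small eigenvalues are understood for hyperbolic curves [Bu] and for restrictions of an ambient metric [DY, Ca]. Cao [Ca, Remark 3.10] predicted similar asymptotics for Kähler–Einstein metrics in higher dimension.

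### New results

We write $a\asymp b$ for $C^{-1}a\le b\le Ca$.

**Theorem A.** *Let $\pi$ be a stable family with smooth general fibre, and let $S_0\subset S$ be compact. There is a constant $C$ with the following property. Every smooth fibre $X_t$, $t\in S_0$, contains a set $O_t$ of at most $C$ points such that $r=d_{\omega_t}(\cdot,O_t)$ satisfies*
$$1+r(x)\ \asymp\ \ell(x)\ \asymp\ 1+|\varphi_t(x)|\ \asymp\ 1+\big|\log\operatorname{Vol}B(x,1)\big|$$
*for all $x\in X_t$, with constant $C$. Moreover $\operatorname{Vol}\{r\ge R\}\le Ce^{-R/C}$ for all $R\geq 0$.*

**Corollary.** (i) *In Theorem A,*
$$\operatorname{diam}(X_t,\omega_t)\asymp\log\Big(3+\log^+\frac1{\operatorname{dist}(t,\pi(Z))}\Big).$$
*For a one-parameter family with $X_0$ not klt, this gives $\operatorname{diam}X_t\asymp\log\log(1/|t|)$.*

(ii) *Every compact Kähler $n$-fold with $\mathrm{Ric}(\omega)=-\omega$ and volume at most $v$ has a set of at most $C=C(n,v)$ points whose distance function $r$ satisfies*
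$$C^{-1}e^{-Cr(x)}\le\operatorname{Vol}B(x,1)\le Ce^{-r(x)/C},\qquad \operatorname{Vol}\{r\ge R\}\le Ce^{-R/C}.$$

**Theorem B.** *On every stable variety, $\varphi\le C-c\,\ell$ for some $c,C>0$.*

Together with [DGG], this gives $1+|\varphi|\asymp\ell$ with no assumption on the singularities.

For the next two theorems, $0$ is a smooth point of $S$, $t$ denotes local coordinates centred at $0$, and $T=\log(1/|t|)$. Let $X^1,\dots,X^{\mathcal A}$ be the irreducible components of $X_0$. Balls in a singular fibre are taken in the metric completion of its regular part, with distinct components at infinite distance.

**Theorem C.** *Let $\pi$ be any stable family; its fibres need not be smoothable. Fix $o^\alpha\in X^\alpha\cap X_0^{\rm reg}$. There are $\theta,C>0$ and points $o_t^\alpha\in X_t^{\rm reg}$ tending to $o^\alpha$ such that, for small $t\neq0$ and $R=\theta\log T$,*
$$d_{GH}\big(B_{X_t}(o_t^\alpha,R),\,B_{X_0}(o^\alpha,R)\big)\le C\,T^{-1/(100n)}$$
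*as pointed spaces. The balls $B_{X_t}(o^\alpha_t,R)$ are disjoint, and the volume of the complement of their union tends to $0$.*

By the Corollary, $R$ has the order of the diameter in Song's setting when $X_0$ is not klt. Stable varieties of fixed dimension and volume occur in finitely many stable families over smooth projective bases [HMX, Ko]. So every sequence of them subconverges, without loss of volume, to the Kähler–Einstein space of a stable variety.

Now let $S$ be a curve and let the general fibre be smooth. At a general point of an $(n-1)$-dimensional component $D$ of $X^\alpha\cap X^\gamma$, $\alpha\neq\gamma$, the family has an equation $xy=t^{k_D}$. With $K=K_{X_0}$, define a weighted graph Laplacian on $\mathbb R^{\mathcal A}$ by
$$V_\alpha=K^n\cdot X^\alpha,\qquad w_{\alpha\gamma}=\sum_{D\subset X^\alpha\cap X^\gamma}\frac{K^{n-1}\cdot D}{k_D},\qquad(\mathcal Lu)_\alpha=\frac1{V_\alpha}\sum_{\gamma\ne\alpha}w_{\alpha\gamma}(u_\alpha-u_\gamma).$$
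Let $0=\nu_0\le\dots\le\nu_{\mathcal A-1}$ be its eigenvalues.

**Theorem D.** *The eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ of the Riemannian Laplacian of $(X_t,\omega_t)$ satisfy*
$$\lim_{t\to0}T\lambda_j=n\,\nu_j\quad(j<\mathcal A),\qquad\lambda_{\mathcal A}\ge e^{-C\sqrt{\log T}}\quad\text{for small }t.$$

The exponent in Theorem C is not optimised, and we do not prove that $\lambda_{\mathcal A}$ is bounded away from zero. The preprint [FS] is needed only for non-smoothable fibres in Theorem C.

## 2. Set-up and quoted results

We write $dd^c=i\partial\bar\partial$, $\mu=\omega^n$ and $V=(2\pi)^nK_{X_t}^n$. The operator $\Delta=\operatorname{tr}_\omega dd^c$ is half the Riemannian Laplacian. Averages are denoted by $\operatorname{avg}$. Constants $c,C>0$ are uniform for $t$ in a compact set.

### Projection to $\mathbb P^n$

The theorems are local on $S$. We therefore assume that $S$ is affine, that $\mathcal O(1)=\omega_{\mathcal X/S}^{[m]}$ is very ample, and that it has sections $\eta_0,\dots,\eta_n$ with no common zero. They define finite maps $p:X_t\to\mathbb P^n$. We measure sections of $\mathcal O(k)$ with the pulled-back Fubini–Study metric and take
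$$\Omega=\Big(\sum|\eta_j|^2\Big)^{1/m},\qquad\chi=\tfrac1m p^*\omega_{FS}.$$
This changes $\varphi_t$ by a bounded function, and
$$\omega_t=\chi+dd^c\varphi_t,\qquad \omega_t^n=e^{\varphi_t}\Omega .$$

Choose sections $\sigma_i$ of some $\mathcal O(k)$ with common zero set $Z$, and put $L=C-\frac1{mk}\log\sum|\sigma_i|^2\ge3$. Then $dd^cL\le\chi$. By Łojasiewicz's inequality, $\log L\asymp\ell$.

Let $Q\ne0$ be a homogeneous polynomial of degree $k$ on $\mathbb P^n$. We scale it so that its Fubini–Study norm $|Q|$ has maximum $1$, and put
$$\Lambda=\Lambda_Q=3-\tfrac1{mk}\log|Q|^2\circ p,\qquad X_t^Q=\{x\in X_t:\Lambda(x)<\infty\}.$$
Then $dd^c\Lambda\le\chi$, with equality on $X_t^Q$. All polynomials below have bounded degree. Hence $\int_{X_t}\Lambda\,\chi^n\le C$, and $\Lambda_Q\le C\Lambda_{Q'}$ whenever $Q$ divides $Q'$.

The $m$-th power of the Jacobian of $p$ is a regular section $J$ of a line bundle on $\mathcal X$, since it is regular at nodes and the fibres are $S_2$. We have $\chi^n=|J|^{2/m}\Omega$. After shrinking $S$, choose polynomials $P_t\not\equiv0$, regular in $t$, vanishing on the image of $\operatorname{Sing}\pi\cup\{J=0\}$. If $P_t$ divides $Q$, then $p$ is an unramified covering on $X_t^Q$, and the Nullstellensatz gives
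$$e^{-C\Lambda}\Omega\le\chi^n\le C\Omega,\qquad L\le C\Lambda.\tag{1}$$

### Quoted results

**(F1)** On a stable variety, $\int\omega^n=V$, $\varphi$ is bounded above, and $\varphi\ge\epsilon\log\operatorname{dist}(\cdot,X^{\rm sing})-C_\epsilon$ for every $\epsilon>0$ ([S]; [SSW, Theorem 2.1]). These constants may depend on the variety. Also $\int_{X^{\rm reg}}\chi\wedge\omega^{n-1}\le V$ [BEGZ]. In a one-parameter family with smooth general fibre, $\omega_t\to\omega_0$ smoothly on compact subsets of $X_0^{\rm reg}$ [S, §4].

**(F2)** If $S$ is smooth and $D\subset S$ is an snc divisor, then $(\mathcal X,\pi^*D)$ is slc [Ko, Chapter 4]. If $D$ is smooth, the pair is plt outside $Z$, by inversion of adjunction.

**(F3)** In a smooth family, $\log(\omega_t^n/|\eta|^{2/m})$ is plurisubharmonic (psh) on the total space, for any local generator $\eta$ of $\mathcal O(1)$ [Sch].

**(F4)** On a compact manifold with $\mathrm{Ric}\ge-1$, the Li–Yau estimates [LY] for $H_s=e^{s\Delta}$ give, for $F\ge0$,
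$$H_1F(x)\le CH_2F(y)\ \text{ if }d(x,y)\le2,\qquad H_sF(x)\ge e^{-Cs}\operatorname*{avg}_{B(y,1)}F\ \text{ if }s\ge1+d(x,y).$$

**(F5)** The completion of each component of the regular part of a stable variety is an $\mathrm{RCD}(-1,2n)$ space, in which the regular part has full measure. This is [FS, Theorem 1.1], applied to the normalisation with its conductor. For smoothable varieties it follows from [SSW]. Such spaces satisfy the Bishop–Gromov inequality and the segment inequality [CC, vR].

Sum the segment inequality over balls of radius $2R$ centred on an $R$-net. Since the total volume is at most $V$, we get, for Borel $f\ge0$ and $R\ge1$,
$$\iint_{d(x,y)\le R}\Big(\inf_\gamma\int_\gamma f\Big)d\mu\,d\mu\le e^{CR}\int f\,d\mu .\tag{2}$$
Here $\gamma$ ranges over minimal geodesics from $x$ to $y$.

**(F6)** (Comparison principle.) Let $u,v$ be smooth $\chi$-psh functions on a complex manifold, with $\{u<v\}$ relatively compact. Let $\Theta$ be a product of $n-j$ closed semipositive $(1,1)$-forms. Then
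$$\int_{\{u<v\}}(\chi+dd^cv)^j\wedge\Theta\le\int_{\{u<v\}}(\chi+dd^cu)^j\wedge\Theta.$$

## 3. Estimates from semistable reduction

### The model

After an alteration of $S$, the components of $\mathcal X$ have geometrically irreducible generic fibres. Fix one component. By semistable reduction [ALT], after a further alteration there is a projective birational morphism $f$ from a smooth variety $\mathcal Y$ onto this component, with the following properties.

The base $S$ is smooth. There are snc divisors $D\subset S$ and $B\subset\mathcal Y$, with $B$ containing the preimage of $D$. In local coordinates adapted to $B$ and $D$, the map $\mathcal Y\to S$ is
$$t_i=\prod_{j\in I_i}x_j,$$
where the *blocks* $I_i$ are disjoint, and $I_i$ is a singleton if $\{t_i=0\}\not\subset D$. By blowing up beforehand, we arrange that the preimages of $\operatorname{Sing}\pi$ and of finitely many other prescribed proper closed sets are unions of components of $B$.

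Let $\Sigma$ be the union of $\operatorname{Sing}\pi$, the locus in the chosen component over which $f$ is not an isomorphism, and the images of the horizontal components of $B$. It meets every fibre in dimension less than $n$. Indeed, the fibres of $\mathcal Y\to S$ have dimension $n$, and over a smooth point of $\mathcal X$ the map $f$ is either an isomorphism or has positive-dimensional fibre.

Call a vertical component of $B$ *principal* if it is not mapped into $\Sigma$. **Each block contains at most one principal component.** Two such components would map onto distinct components of $\pi^{-1}\{t_i=0\}$, which meet only in $\operatorname{Sing}\pi$. Their intersection would then lie in $f^{-1}(\operatorname{Sing}\pi)$. That set is a union of components of $B$, so it would contain one of the two, a contradiction.

Delete one coordinate from each block, choosing the principal one if there is one. The remaining coordinates $z_1,\dots,z_n$ are coordinates on the fibres over $S\setminus D$. Let $\mathcal J$ be the set of $j$ with $\{z_j=0\}\subset B$. All these divisors map into $\Sigma$. By the slc statement in (F2),
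$$f^*\Omega\le C\prod_{j\in\mathcal J}|z_j|^{-2}\,dV(z).\tag{3}$$

**Lemma 1.** *In any stable family, for each $t\in S_0$ there is a polynomial $Q$ of bounded degree, divisible by $P_t$, such that*
$$-C\log\Lambda_Q\le\varphi_t\le C\quad\text{on }X_t^Q.\tag{4}$$

*Proof.* For any $Q$ divisible by $P_t$, the function $\varphi_t-\epsilon\Lambda$ attains its maximum on $X_t^Q$. At that point $\omega_t\le(1+\epsilon)\chi$, so $\varphi_t\le C$ there by (1). Letting $\epsilon\to0$ gives the upper bound.

For the lower bound, Noetherian induction reduces us to $t$ in a dense Zariski open subset of $S$. So we may use the model above, with $t\notin D$. We treat the components of $\mathcal X$ separately and multiply the resulting polynomials. We work locally on the new base and choose $Q\not\equiv0$, regular in $t$ and divisible by $P_t$, vanishing on $p(\Sigma)$.

Let $u_a$ be sections of a very ample bundle $M$ which embed $\mathcal Y$, and let $\omega_{\mathcal Y}$ be the induced Kähler form. For large $k$ there are sections $w_b$ of $f^*\mathcal O(k)\otimes M^{-1}$ with common zero set $f^{-1}\Sigma$. Put
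$$\rho_0=\tfrac1{mk}\log\sum_{a,b}|u_aw_b|^2-C_0,\qquad\rho_E=\rho_0+\epsilon_0\log|\sigma_E|^2 .$$
Here $E$ runs over the components of $B$ in $f^{-1}\Sigma$, and $\sigma_E$ is a defining section of $E$. Take $\epsilon_0$ small and $C_0$ large. Then each of these functions $\rho_\beta$ satisfies
$$\chi+dd^c\rho_\beta\ge c\,\omega_{\mathcal Y},\qquad -\rho_\beta\asymp-\rho_0\le C\Lambda,$$
and $\sum_\beta 2n/|\rho_\beta|\le1$.

Set $v=-2n\sum_\beta\log(-\rho_\beta)$. On the fibres,
$$\chi+dd^cv\ \ge\ 2n\sum_\beta\Big(\frac{\chi+dd^c\rho_\beta}{|\rho_\beta|}+\frac{i\partial\rho_\beta\wedge\bar\partial\rho_\beta}{\rho_\beta^2}\Big)\ \ge\ \frac c{\rho_0^2}\Big(\omega_{\mathcal Y}+\sum_{j\in\mathcal J}\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2}\Big).$$
By (3), $(\chi+dd^cv)^n\ge c|\rho_0|^{-2n}\Omega\ge ce^v\Omega$.

By (F1), for $0<\epsilon<1/2$ the function $\varphi_t-(1-\epsilon)v-\epsilon\rho_0$ attains its minimum outside $\Sigma$. At that point $\omega_t\ge(1-\epsilon)(\chi+dd^cv)$, so $\varphi_t\ge v-C$. The minimum is therefore at least $\epsilon(v-\rho_0)-C\ge-C'$. Letting $\epsilon\to0$ gives $\varphi_t\ge v-C'\ge-C\log\Lambda$. ∎

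**Lemma 2.** *Suppose the general fibre is smooth. For each $k$ there are $\delta,C>0$ such that*
$$\int_{X_t}e^{\delta\Lambda_Q-L}\,\Omega\le C$$
*for every smooth $X_t$, $t\in S_0$, and every $Q$ of degree $k$.*

*Proof.* Multiply the base by the projective space of all $Q$. Take a model in which the preimages of $Z$ and $\{Q\circ p=0\}$ are unions of components of $B$. By Fatou's lemma it suffices to treat parameters outside $D$.

Since the general fibre is smooth, $f^*\Omega$ has no horizontal poles. Thus
$$f^*\Omega\asymp|h|^{2/m}\prod_{j\in\mathcal J\text{ vertical}}|z_j|^{-2}\,dV(z)$$
with $h$ holomorphic. A vertical component $E$ over $\{t_i=0\}$ has log discrepancy $\operatorname{ord}_E(h)/m$ with respect to $(\mathcal X,\pi^*\{t_i=0\})$. If $E$ is not principal, it is exceptional. By (F2), either $h$ vanishes on $E$ or $f(E)\subset Z$. Hence
$$|h|^{2/m}e^{-L}\le C\prod|x_j|^c,$$
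where the product runs over the non-principal vertical components.

The function $|Q\circ p\circ f|$ is comparable to a monomial that involves no principal component. For small $\delta$, the integrand is therefore at most $C\prod_{j=1}^n|z_j|^{-2+c'}dV(z)$ with $c'>0$. Finitely many charts suffice. ∎

**Lemma 3.** *Let $X$ be a fibre, and let $Q$ be divisible by $P_t$ and satisfy (4). Then*
$$\mu\{\Lambda\ge a\}\le C\,\frac{\log a}a\qquad(a\ge3).\tag{5}$$
*If $\beta\ge0$ is a smooth closed $(1,1)$-form on a connected component $X'$ of $X^Q$, then*
$$\int_{X'}\beta\wedge\omega^{n-1}\ge\int_{X'}\beta\wedge\chi^{n-1}.\tag{6}$$

*Proof.* Suppose $\varphi\le C_0$. Put $\epsilon=C_1(\log a)/a$ and $v=C_0+1-\epsilon\Lambda$. We may assume $\epsilon<1$. If $C_1$ is large, (4) gives
$$\{\Lambda<1/\epsilon\}\subset\{\varphi<v\}\subset\{\Lambda<a\}.$$
Since $\chi+dd^cv=(1-\epsilon)\chi$, (F6) gives on each component
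$$\int_{\{\Lambda<a\}}\omega^j\wedge\Theta\ge(1-\epsilon)^j\int_{\{\Lambda<1/\epsilon\}}\chi^j\wedge\Theta .$$
For (5), take $j=n$ and use $\int\Lambda\chi^n\le C$ and $\int\chi^n=\int\omega^n=V$. For (6), take $\Theta=\beta$ and let $a\to\infty$. ∎

## 4. The upper bound for the potential

Say that $u$ has a *log-log pole* at a point $q$ of a manifold if
$$u\le C-c\log\log\frac1{\operatorname{dist}(\cdot,q)}$$
near $q$, for some $c,C>0$. The next lemma is an analogue of Izumi's inequality for these poles. Propagating estimates across the necks of a semistable model is an idea also used by Y. Li [Li].

**Lemma 4.** *Let $W$ be a normal quasi-projective variety, $u$ a psh function near $z\in W$, and $f:Y\to W$ a resolution. Suppose $u\circ f$ has a log-log pole at one point $q\in f^{-1}(z)$. Then $u\circ\gamma$ has a log-log pole at $0$ for every morphism $\gamma:(\Gamma,0)\to(W,z)$ from a smooth algebraic curve.*

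*Proof.* We may assume that $W$ and $Y$ are projective and that $u\le-1$. Finite covers of $\Gamma$ do not affect the conclusion, so we may assume that $\gamma$ lifts to $Y$.

Blow up $f^{-1}(z)\times\{0\}$ and $(q,0)$ in $Y\times\Gamma$, and apply semistable reduction over $\Gamma$. We obtain a smooth $\mathcal Y\to\Gamma$ with reduced snc central fibre and nearby fibres $\mathcal Y_\tau=Y$. The preimages of $(z,0)$ and $(q,0)$ are unions of components of $\mathcal Y_0$.

Let $I$ be the set of components over $(z,0)$. Their union is connected, because $W\times\Gamma$ is normal. The graph of $\gamma$ is a section, so it meets $\mathcal Y_0$ at a smooth point of $\mathcal Y_0$. This point lies on a member of $I$.

Give $\mathcal Y_\tau$ the restriction of a Kähler metric on $\mathcal Y$, and put $b=\log(1/|\tau|)$. For $E\in I$, choose a metric on $\mathcal O(E)$ with $|\sigma_E|\le1$, and with equality outside a small neighbourhood of $E$. On $\mathcal Y_\tau$ put
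$$\zeta=-b^{-1}\sum_{E\in I}\log|\sigma_E|.$$
This function is supported where $u$ is defined. It satisfies $0\le\zeta\le C$ and $|\Delta\zeta|\le C/b$. Since $-u$ is positive and superharmonic, the logarithmic Caccioppoli inequality for $w=\log(-u)$ gives
$$\int\zeta^2|\nabla w|^2\le4\int|\nabla\zeta|^2\le C/b.\tag{7}$$
Moreover $\zeta\ge1/2$, for small $\tau$, near any compact subset of $\mathcal Y_0$ that meets only members of $I$.

For each $E\in I$, take a large connected smooth domain, relatively compact in $E\cap\mathcal Y_0^{\rm reg}$, and transport it to $\mathcal Y_\tau$. By (7) and the Poincaré inequality, the means of $w$ over its subsets of volume at least $c$ differ by $O(1)$.

At a general point of $E\cap E'$, with $E,E'\in I$, use coordinates $(x,y,\xi)$ with $\tau=xy$. Write $x=e^{-s+i\vartheta}$, where $0\le s\le b$. By conformal invariance in the variable $x$, (7) gives
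$$\int|\partial_sw|^2\,ds\,d\vartheta\,dV(\xi)\le C/b.$$
By Cauchy–Schwarz, the means of $w$ over the slices $s=\text{const}$ differ by $O(1)$.

Since the union of $I$ is connected, all these means agree up to $O(1)$. Near a component over $(q,0)$, and away from the other components, we have $\operatorname{dist}(\cdot,q)\le C|\tau|$. There $w\ge\log\log b-C$. So the mean of $w$ over a small fixed coordinate ball centred at the section is at least $\log\log b-C$. The mean value inequality and Jensen's inequality give $-u(\gamma(\tau))\ge c\log b$. ∎

**Proposition 5.** *The inequality $\varphi\le C-c\log L$ holds*

(a) *on every stable variety $X$;*

(b) *uniformly on the smooth fibres over $S_0$ of a stable family with smooth general fibre.*

Part (a) is Theorem B.

*Proof.* Locally, $\phi=\log(\omega^n/|\eta|^{2/m})$ differs from $\varphi$ by a bounded function. It is bounded above by Lemma 1. It is psh on a dense Zariski open set, by (F3) in case (b). So it extends as a psh function to normalisations and resolutions.

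*Step 1: poles along curves in case (a).* This is a quantitative form of an argument of Berndtsson [BG, Lemma 2.7]. Let $W$ be a component of the normalisation of $X$, and let $z\in W$ lie over $Z$. On a log resolution, some point $q$ over $z$ lies on a divisor $\{x_1=0\}$ of discrepancy $-1$. In adapted coordinates $(x_1,\xi)$ centred at $q$,
$$\Omega\ge c|x_1|^{-2}dV\quad\text{where }1/2\le|\xi_i|\le1\text{ for all }i.$$

Let $M(b)$ be the supremum of $e^\phi$ on $\{|x_1|\le e^{-b}/2,\ |\xi_i|\le1/4\}$. By the Poisson inequality, $e^\phi$ has mean at least $cM(b)$ on each coordinate torus with $e^{-b}\le|x_1|\le1$ and $1/2\le|\xi_i|\le1$. Hence $V\ge cbM(b)$. So $\phi$ has a log-log pole at $q$. By Lemma 4, it has one along every algebraic curve through $z$.

*Step 2: poles along curves in case (b).* Let $\gamma:(\Gamma,0)\to\mathcal X$ be an algebraic curve with $z=\gamma(0)\in Z$, whose general point lies in a smooth fibre. Pull the family back to a finite cover of $\Gamma$. Then $\gamma$ is a section, $\mathcal X$ is normal, and we may assume there is a semistable resolution $f:\mathcal Y\to\mathcal X$. Write
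$$K_{\mathcal Y}+\sum(1-a_i)E_i=f^*(K_{\mathcal X}+X_0),\qquad a_i\ge0,$$
where the $E_i$ are the components of $\mathcal Y_0$.

Since $X_0$ is not klt at $z$, the pair is not plt at $z$. The strict transforms of the components of $X_0$ have $a_i=0$. So at least two components with $a_i=0$ meet $f^{-1}(z)$. By the connectedness theorem [KM, Theorem 5.48], the union of the components with $a_i=0$ is connected near $f^{-1}(z)$. Hence two of them meet at a point $q\in f^{-1}(z)$.

Take coordinates $(x_1,x_2,\xi)$ at $q$ in which these two are $\{x_1=0\}$ and $\{x_2=0\}$, and $t=x_1x_2\xi_1\cdots\xi_j$. Where $1/2\le|\xi_i|\le1$ for all $i$,
$$\Omega\wedge\frac{i\,dt\wedge d\bar t}{|t|^2}\ge c|x_1x_2|^{-2}dV.$$
Define $M(b)$ as before, now with $|x_1|,|x_2|\le e^{-b}/2$. Integrating $\int_{X_t}e^{\varphi_t}\Omega=V$ over $e^{-2b-n}\le|t|\le1$ gives $Cb\ge cb^2M(b)$. So $\phi$ has a log-log pole at $q$. By Lemma 4, it has one along $\gamma$.

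*Step 3: uniformity.* Take a resolution of $X$, respectively of the original $\mathcal X$, on which the preimage of $Z$ is an snc divisor. In local algebraic coordinates write it as $\{z_1\cdots z_j=0\}$. Then
$$L\le C+C\max_{i\le j}\log(1/|z_i|).$$
Subtract a constant so that $\phi\le0$ on the unit polydisc.

Steps 1 and 2 apply to the curve $z_1\mapsto(z_1,\xi)$ for almost every $\xi$. So for some integer $k$, the inequality
$$\phi(z_1,\xi)\le k-k^{-1}\log\log(1/|z_1|)\qquad(0<|z_1|<1/3)$$
holds for all $\xi$ in a subset of $\{|\xi|<1/4\}$ of positive measure. Apply the sub-mean value inequality in $\xi$ on balls of radius $1/2$. Since $\phi\le0$, this gives
$$\phi(z_1,\xi)\le C-c\log\log(1/|z_1|)$$
for every $|\xi|<1/4$. The same holds for $z_2,\dots,z_j$. Compactness finishes the proof. ∎

## 5. Proof of Theorem A

Let $X=X_t$ be smooth, and take $Q$ from Lemma 1.

**Step 1: a crude bound on the metric.** The Chern–Lu inequality for $p$ gives
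$$\Delta\log\operatorname{tr}_\omega\chi\ge-1-A\operatorname{tr}_\omega\chi$$
with $A$ uniform. So $G=\log\operatorname{tr}_\omega\chi-(A+2)\varphi-\Lambda$ satisfies $\Delta G\ge\operatorname{tr}_\omega\chi-C$ on $X^Q$. It tends to $-\infty$ at the boundary. The maximum principle and (4) give $G\le C$. With (1) and $\omega^n=e^\varphi\Omega$, we obtain
$$e^{-C\Lambda}\chi\le\omega\le e^{C\Lambda}\chi.\tag{8}$$

**Step 2: short paths.** We use the classical length–area method. For related ways of turning potential estimates into distance estimates, see [GGZ].

**Lemma 6.** *Let $x\in X^Q$, $a=\Lambda(x)$ and $1\le\sigma\le a$. There is a point $y$ with*
$$\Lambda(y)\le C\sigma,\qquad d(x,y)\le C\sqrt{\log a\cdot\log(2a/\sigma)}.$$

*Proof.* Take a projective line through $p(x)$ and a point where $|Q|=1$. Parametrise it by $[e_0+\zeta e_1]$, with $e_0,e_1$ orthonormal and $[e_0]=p(x)$. The polynomial $q(\zeta)=Q(e_0+\zeta e_1)$ has bounded degree, and its largest coefficient is comparable to $1$. Where $q\ne0$, put
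$$u(\zeta)=\sum_{y\in p^{-1}(\zeta)}\Big(\varphi(y)+\tfrac1m\log(1+|\zeta|^2)\Big),\qquad g=u_{\zeta\bar\zeta}.$$
The form $dd^cu$ is the sum of the restrictions of $\omega$ to the sheets. So every lift to $X$ of a path in $\{q\ne0\}$ has length at most $\int\sqrt{2g}\,|d\zeta|$.

By (4), $u\le C$ on $|\zeta|\le2$ and $u(0)\ge-C\log a$. Thus $u$ extends subharmonically across the zeros of $q$. Jensen's formula gives
$$\int_{|\zeta|<2}g\log\frac2{|\zeta|}\,dA\le C\log a.$$

Put $s_0=e^{-C_1a}$ and $s_1=e^{-\sigma}$. If $C_1$ is large, then $\Lambda\le a+C$ over $|\zeta|\le s_0$. By (8), lifts of radii of this disc have length at most $1$. On the annulus $s_0<|\zeta|<s_1$, Cauchy–Schwarz gives
$$\int_0^{2\pi}\!\!\int_{s_0}^{s_1}\sqrt{g(se^{i\vartheta})}\,ds\,d\vartheta\le C\sqrt{\log a}\,\Big(\int_{s_0}^{s_1}\frac{ds}{s\log(2/s)}\Big)^{1/2}\le C\sqrt{\log a\cdot\log\frac{2a}\sigma}.$$

Since $q$ has bounded degree, $|q(s_1e^{i\vartheta})|\ge cs_1^{\deg Q}$ for at least half of the angles. Among these, choose an angle whose ray avoids the zeros of $q$ and for which the inner integral is at most four times its mean. Lift this ray starting from $x$, and let $y$ be its endpoint. ∎

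Take $\sigma=1$. Every $x\in X^Q$ is then within $C\log\Lambda(x)$ of the set $N=\{\Lambda\le C_2\}$, for a uniform $C_2$. By (8), unit balls centred in $N$ have volume at least $c$. Let $O_t$ be a maximal $2$-separated subset of $N$. It has at most $C$ points. Put
$$a(x)=\inf_{B(x,1)}\Lambda .$$
We have shown that $r\le C\log a$ on $X$.

**Step 3: a Harnack inequality.** By (4), the function $F=\Lambda+\varphi+C$ satisfies $F\asymp\Lambda$. As distributions,
$$\Delta F\le\operatorname{tr}_\omega\chi+(n-\operatorname{tr}_\omega\chi)=n.$$
Hence $H_sF\le F+ns$. Now (F4) gives
$$c\,a(x)\le H_1\Lambda(x)\le C\inf_{B(x,2)}\Lambda .$$
In particular, $a(x)\le Ca(x')$ whenever $d(x,x')\le1$. Iterating along a geodesic to $O_t$ gives $\log a\le C(1+r)$. Thus
$$1+r\asymp\log a.\tag{9}$$
By (4) and Jensen's inequality, $H_1\varphi\ge-C\log H_1\Lambda$. Since $\Delta\varphi\le n$,
$$\varphi+n\ge H_1\varphi\ge-C\log a.\tag{10}$$

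**Step 4: volumes.** The Bishop–Gromov inequality gives $\mu(B(x,1))\ge e^{-C(1+r(x))}$. On the other hand, $B(x,1)\subset\{\Lambda\ge a(x)\}$ and $\{r\ge R\}\subset\{\Lambda\ge e^{R/C}\}$. So (5) and (9) give
$$\mu(B(x,1))\le Ce^{-r(x)/C},\qquad\mu\{r\ge R\}\le Ce^{-R/C}.$$

**Step 5: comparison with $L$.** We have $\mu\le C\Omega$. So Lemma 2, Jensen's inequality and Step 4 give
$$\delta a(x)-\operatorname*{avg}_{B(x,1)}L\le\log\frac C{\mu(B(x,1))}\le C\log a(x).$$
Since $\Delta(L+\varphi)\le n$ and $\varphi\le C$, (F4) and (10) give
$$L(x)+C\ge H_1L(x)+H_1\varphi(x)\ge c\,a(x)-C\log a(x).$$
Therefore
$$a\le CL.\tag{11}$$
Proposition 5, (10) and (11) now yield
$$\log L\le C(1+|\varphi|)\le C'\log a\le C''\log L.$$
Together with (9) and Step 4, this proves Theorem A. ∎

*Proof of the Corollary.* The connected manifold $X_t$ is covered by $C$ closed balls of radius $\max r$. Its diameter is at least $\max r$, and at least $c$ by volume comparison. Hence $\operatorname{diam}X_t\asymp\max_{X_t}\ell$.

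For $x\in X_t$ we have $\operatorname{dist}(x,Z)\ge c\operatorname{dist}(t,\pi(Z))$. Conversely, $(z,t)\mapsto\operatorname{dist}(z,X_t)$ is semialgebraic, and it is continuous because $\pi$ is open and proper. Łojasiewicz's inequality gives $\operatorname{dist}(z,X_t)\le C\operatorname{dist}(\pi(z),t)^c$. This proves (i).

The manifolds in (ii) occur in finitely many stable families over projective bases, by boundedness and projectivity of the moduli space [Ko, SSW]. Apply Theorem A to these families. ∎

## 6. Proof of Theorem C

Let $Q$ be the product of the polynomials given by Lemma 1 for $X_0$ and $X_t$. Then (4) and (5) hold on both fibres with $\Lambda=\Lambda_Q$.

**Step 1: a holomorphic identification.** Let $U=\{\Lambda<c_0T\}\subset X_0$, with $c_0$ small. Since $P_0$ divides $Q$, we have $|P_0|\ge|t|^{1/4}$ on $p(\overline U)$. Hence $|P_{t'}|\ge\frac12|t|^{1/4}$ there for all $|t'|\le|t|^{1/2}$.

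Over this product set, $\mathcal X\to\mathbb P^n\times S$ is an unramified covering. We obtain biholomorphisms $\iota_{t'}$ from $U$ onto $\{\Lambda<c_0T\}\subset X_{t'}$ which commute with $p$.

The function $b_{t'}=\log(\iota_{t'}^*\Omega/\Omega)$ is pluriharmonic in $(x,t')$ and vanishes at $t'=0$. It is $O(T)$, because $c|P_{t'}|^C\le|J|\le C$. The gradient estimate for harmonic functions gives $|b_t|\le CT|t|^{1/2}\le1$.

Put $\psi=\varphi_0$, $\psi'=\iota_t^*\varphi_t+b_t$, $\omega=\omega_0$ and $\omega'=\iota_t^*\omega_t$. Both $\psi$ and $\psi'$ solve
$$(\chi+dd^cu)^n=e^u\Omega\quad\text{on }\overline U,$$
and both lie between $-C\log\Lambda$ and $C$.

**Step 2: the potentials are close.** Let $\epsilon=C_3(\log T)/T$ and
$$v=(1-\epsilon)\psi-\epsilon(\Lambda+C_4)+n\log(1-\epsilon).$$
Choose $C_4$ so that $\psi\ge-\Lambda-C_4$. Then
$$(\chi+dd^cv)^n=(1-\epsilon)^ne^\psi\Omega\ge e^v\Omega.$$
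If $C_3$ is large, $v<\psi'$ on $\partial U$. So $v\le\psi'$ on $U$ by the maximum principle. By symmetry,
$$|\psi-\psi'|\le C\Lambda\,\frac{\log T}T\quad\text{on }U.\tag{12}$$

**Step 3: the metrics are close in mean.** Put $U_1=\{\Lambda<\sqrt T\}$ and $\delta=T^{-1/2}\log T$. By (5), the set $\{\Lambda\ge\sqrt T/2\}$ has measure at most $C\delta$ in both fibres.

The function $(1-\epsilon)\psi'-\epsilon\Lambda+1$ is larger than $\psi$ on $U_1$ and smaller than $\psi$ on $\partial U$. So (F6) gives
$$(1-\epsilon)\int_{U_1}\omega'\wedge\omega^{n-1}\le V.$$
Let $\kappa_i$ be the eigenvalues of $\omega'$ with respect to $\omega$. It follows that $\int_{U_1}\sum(\kappa_i-1)\,d\mu\le C\delta$. By (12), $|\sum\log\kappa_i|\le C\delta$ on $U_1$. Since $\kappa-1-\log\kappa\ge(\sqrt\kappa-1)^2$,
$$\int_{U_1}\sum_i(\sqrt{\kappa_i}-1)^2\,d\mu\le C\delta.$$
Integration by parts and (F1) also give
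$$\int_{U_1}|\nabla\Lambda|^2d\mu=2\int(\sqrt T-\Lambda)_+\Delta\Lambda\,d\mu\le C\sqrt T.$$
Therefore the function
$$f=\mathbf 1_{U_1}\Big(\max_i|\sqrt{\kappa_i}-1|+T^{-1/2}|\nabla\Lambda|\Big)$$
satisfies $\int f\,d\mu\le C\sqrt\delta\le T^{-1/5}$ for large $T$.

**Step 4: most distances are close.** Write $d,d'$ for the distances of $X_0$ and $X_t$, and regard $U_1$ as a subset of both. Put $\tau=T^{-1/10}$.

Suppose a minimal $d$-geodesic from $x$ to $y$ has $\Lambda(x)<\sqrt T/2$ and $\int_\gamma f\le\tau$. The second term of $f$ keeps it inside $U_1$. The first term then gives $d'(x,y)\le d(x,y)+\tau$. The same holds with the two fibres exchanged.

Call $(x,y)\in U_1\times U_1$ *bad* if $\min(d,d')\le10R$ and $|d-d'|>\tau$. The two volume measures are comparable on $U_1$ by (12). By (2) and Chebyshev's inequality, the bad pairs have measure at most
$$e^{CR}T^{-1/10}+C\delta\le T^{-1/12},$$
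provided $R=\theta\log T$ with $\theta$ small.

Let $G$ be the set of $x\in U_1$ whose bad partners have measure at most $T^{-1/24}$. The complement of $G$ has measure at most $CT^{-1/24}$ in either fibre.

**Step 5: the approximation.** Put $s=T^{-1/(100n)}$. By Bishop–Gromov, a $d$-ball of radius $s$ centred in $B_d(o^\alpha,4R)$ has measure at least $T^{-C\theta-1/50}$. For small $\theta$ this is much larger than $T^{-1/24}$. So every such ball meets $G$.

For $x,y\in G\cap B_d(o^\alpha,4R)$, we can likewise find $z\in U_1\cap B_d(x,s)$ such that neither $(x,z)$ nor $(y,z)$ is bad. Then
$$d'(x,y)\le d'(x,z)+d'(z,y)\le d(x,y)+4s.\tag{13}$$

Choose $o_t^\alpha\in G\cap B_d(o^\alpha,s)$, and view it in $X_t$. By (13), $B_{d'}(o_t^\alpha,2)$ contains $G\cap B_d(o^\alpha,1)$, so it has volume at least $c$. We may therefore repeat the argument in $X_t$. Every point of $B_{d'}(o_t^\alpha,4R)$ is within $s$ of $G$, and $d\le d'+4s$ on the part of $G$ in that ball.

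Thus the identity of $G$ gives a pointed $Cs$-approximation between the two $R$-balls. For $\gamma\ne\alpha$ we have $d(o_t^\alpha,o_t^\gamma)=\infty$, and hence $d'(o_t^\alpha,o_t^\gamma)\ge4R$. So the balls are disjoint. By (13) they contain the sets $G\cap B_d(o^\alpha,R-1)$, whose total $\omega_t^n$-measure tends to $V$ by (12). ∎

## 7. Proof of Theorem D

**Lemma 7.** *There is a constant $C$ such that, for small $t$, every eigenfunction $u$ on $X_t$ with eigenvalue $\lambda\le e^{-C\sqrt{\log T}}$ satisfies $\sup|u|\le C\|u\|_{L^2}$.*

*Proof.* Put $F=L+\varphi_t+C$. By Theorem A we may arrange $F\asymp L$ and $F\ge1$. We also have $F\le CT$ and $\Delta F\le n$.

Fix a small $\epsilon>0$, and let $F(x)$ be large. By (11), some $x'\in B(x,1)$ has $\Lambda(x')\le CF(x)$. Apply Lemma 6 at $x'$ with $\sigma=\min(\epsilon F(x),\Lambda(x'))$. Using $L\le C\Lambda$, we get a point $y$ with
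$$F(y)\le C\epsilon F(x),\qquad d(x,y)\le C_\epsilon\sqrt{\log F(x)}.$$
By (F4), the mean of $F$ on $B(y,1)$ is at most $CF(y)$. If $\epsilon$ is small enough, $F\le F(x)/2$ on at least half of this ball.

The resolvent $(1-\Delta)^{-1}=\int_0^\infty e^{-s}H_s\,ds$, evaluated at $x$, is a probability measure. By (F4), it gives mass at least $e^{-C\sqrt{\log F(x)}}$ to the set $\{F\le F(x)/2\}$. Also $(1-\Delta)^{-1}F\le F+n$.

Let $v=(1-\Delta)^{-1}\log F$, so that $0\le v\le C\log T$. Integrate the inequality $-\log s\ge1-s+c\mathbf 1_{\{s\le1/2\}}$, with $s=F/F(x)$, against this probability measure. We get
$$-\Delta v(x)=\log F(x)-v(x)\ge-\frac n{F(x)}+e^{-C\sqrt{\log F(x)}}.$$
So, for a uniform $C_5$, a multiple $\tilde v$ of $v$ satisfies
$$\Delta\tilde v\le-1\ \text{ on }\{F>C_5\},\qquad 0\le\tilde v\le e^{C\sqrt{\log T}}.$$

Let $M=\sup|u|$. The functions $\pm u-\lambda M\tilde v$ are subharmonic on $\{F>C_5\}$. Hence
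$$M\le\sup_{\{F\le C_5\}}|u|+\lambda M\sup\tilde v.$$
By Theorem A, unit balls centred in $\{F\le C_5\}$ have volume at least $c$. The local mean value inequality bounds the first term by $C\|u\|_{L^2}$. The second term is at most $M/2$ by the hypothesis on $\lambda$. ∎

**The gap.** Take $L^2$-normalised eigenfunctions as in Lemma 7 along a sequence $t\to0$. By (F1), a subsequence converges locally smoothly on $X_0^{\rm reg}$. The Dirichlet energies tend to $0$, so the limit is a constant $u_\alpha$ on each component.

The functions are uniformly bounded and no volume is lost. So orthonormal eigenfunctions converge to orthonormal vectors for the inner product $(2\pi)^n\sum V_\alpha u_\alpha u_\alpha'$. There are at most $\mathcal A$ such vectors. This proves the bound on $\lambda_{\mathcal A}$.

**Test functions.** Let $k$ be divisible by all the $k_D$. Then $kX^\alpha$ is Cartier outside a closed set $W\subset X_0^{\rm sing}$ of dimension at most $n-2$. For large $l$, choose generators $\sigma_j$ of $\mathcal O(l)(-kX^\alpha)$. Regard them as sections of $\mathcal O(l)$ and put
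$$f_\alpha=-\frac1{2kT}\log\sum_j|\sigma_j|^2\quad\text{on }X_t.$$
Since $t^k$ lies in the ideal of $kX^\alpha$, these functions are uniformly bounded. On $X_0^{\rm reg}$ they converge to the indicator function of $X^\alpha$. Moreover
$$dd^cf_\alpha=\frac{ml\chi-\beta_\alpha}{2kT},$$
where $\beta_\alpha\ge0$ is the Fubini–Study form defined by the $\sigma_j$. It is smooth outside $W$, and $\int_{X_t}\beta_\alpha\wedge\omega_t^{n-1}=mlV$.

It follows that
$$\int|\nabla f_\alpha|^2d\mu\le C\int|\Delta f_\alpha|\,d\mu\le C/T.$$
By the min–max principle, $\lambda_{\mathcal A-1}\le C/T$. So Lemma 7 applies to the first $\mathcal A$ eigenfunctions.

**Intersection numbers.** The preimage under $p$ of a general line misses $W$. By Crofton's formula,
$$M_{\alpha\gamma}:=\frac1{(2\pi)^nk}\int_{X^\gamma}(ml\chi-\beta_\alpha)\wedge\chi^{n-1}$$
equals $m^{1-n}$ times the degree of $X^\alpha$ on the part of such a curve lying in $X^\gamma$. The local equations $xy=t^{k_D}$ give $M_{\alpha\gamma}=w_{\alpha\gamma}$ for $\alpha\ne\gamma$. Since $\sum_\alpha X^\alpha=\operatorname{div}(t)$, the symmetric matrix $M$ has zero row sums. In particular, $\int_{X_0}\beta_\alpha\wedge\chi^{n-1}=mlV$.

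By (6), for each $\gamma$,
$$\int_{X^\gamma}\beta_\alpha\wedge\omega_0^{n-1}\ge\int_{X^\gamma}\beta_\alpha\wedge\chi^{n-1}.$$
By Fatou's lemma, the left sides sum to at most $mlV$. So equality holds for each $\gamma$, and no mass of $\beta_\alpha\wedge\omega_t^{n-1}$ concentrates on $X_0^{\rm sing}$ as $t\to0$. The same argument applies to $\chi\wedge\omega_t^{n-1}$.

**The limit equation.** Let $u$ be one of the first $\mathcal A$ normalised eigenfunctions, so that $2\Delta u=-\lambda u$. Integration by parts gives
$$-T\lambda\int_{X_t}uf_\alpha\,\omega_t^n=\frac nk\int_{X_t}u\,(ml\chi-\beta_\alpha)\wedge\omega_t^{n-1}.$$
Pass to a subsequence on which $T\lambda\to\lambda_*$ and $u\to(u_\gamma)$. Since $u$ is uniformly bounded and no mass concentrates, we obtain
$$-\lambda_*V_\alpha u_\alpha=n\sum_\gamma M_{\alpha\gamma}u_\gamma.$$
That is, $n\mathcal Lu=\lambda_*u$. The $\mathcal A$ limit vectors form an orthonormal basis, so the limits of $T\lambda_j$ are the numbers $n\nu_j$, in order. Every sequence $t\to0$ has such a subsequence, which proves the theorem. ∎

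## References

- [ALT] K. Adiprasito, G. Liu, M. Temkin, *Semistable reduction in characteristic 0*, arXiv:1810.03131.
- [BG] R. Berman, H. Guenancia, *Kähler–Einstein metrics on stable varieties and log canonical pairs*, GAFA 24 (2014).
- [BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).
- [Bu] M. Burger, *Small eigenvalues of Riemann surfaces and graphs*, Math. Z. 205 (1990).
- [Ca] J. Cao, *Asymptotics of small eigenvalues on degenerations of Kähler manifolds*, arXiv:2605.08023.
- [CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
- [DY] X. Dai, K.-I. Yoshikawa, *Degeneration of Riemann surfaces and small eigenvalues of the Laplacian*, arXiv:2509.06151.
- [DGG] E. Di Nezza, V. Guedj, H. Guenancia, *Families of singular Kähler–Einstein metrics*, arXiv:2003.08178.
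- [FHJ] X. Fu, H.-J. Hein, X. Jiang, *A continuous cusp closing process for negative Kähler–Einstein metrics*, arXiv:2401.11468.
- [FS] X. Fu, J. Song, *Twisted Kähler–Einstein metrics and orbifold fundamental groups for log canonical pairs*, arXiv:2612.04996.
- [GGZ] V. Guedj, H. Guenancia, A. Zeriahi, *Diameter of Kähler currents*, J. Reine Angew. Math. (2025).
- [GSS] B. Guo, J. Song, J. Sturm, *Ricci entropy, RCD structures and Kähler spaces*, arXiv:2609.28986.
- [HMX] C. Hacon, J. McKernan, C. Xu, *Boundedness of moduli of varieties of general type*, JEMS 20 (2018).
- [Ko] J. Kollár, *Families of varieties of general type*, Cambridge, 2023.
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.
- [Li] Y. Li, *Uniform Skoda integrability and Calabi–Yau degeneration*, Anal. PDE 17 (2024).
- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
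- [vR] M.-K. von Renesse, *On local Poincaré via transportation*, Math. Z. 259 (2008).
- [Ru] W.-D. Ruan, *Degeneration of Kähler–Einstein manifolds I: the normal crossing case*, arXiv:math/0303112.
- [Sch] G. Schumacher, *Positivity of relative canonical bundles and applications*, Invent. Math. 190 (2012).
- [S] J. Song, *Degeneration of Kähler–Einstein manifolds of negative scalar curvature*, arXiv:1706.01518.
- [SSW] J. Song, J. Sturm, X. Wang, *Riemannian geometry of Kähler–Einstein currents III*, arXiv:2003.04709.
- [Ta] R. Tang, *$L^\infty$-estimates of Kähler–Einstein potentials on stable varieties*, arXiv:2606.24481.
- [Ti] G. Tian, *Degeneration of Kähler–Einstein manifolds I*, Proc. Sympos. Pure Math. 54 (1993).
- [Zh] Y. Zhang, *Collapsing of negative Kähler–Einstein metrics*, arXiv:1505.04728.
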